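\documentclass{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{corollary*}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Cs}{\mathrm{C}^*}
\newcommand{\Cr}{\mathrm{C}^*_r}
\newcommand{\F}{\mathbb F}
\newcommand{\C}{\mathbb C}
\newcommand{\M}{\mathbb M}
\newcommand{\K}{\mathbb K}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title{Lifting properties of reduced group $\mathrm{C}^*$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

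\begin{abstract}
We prove that the reduced $\Cs$-algebra of a discrete group $G$ has the local lifting property if and only if $G$ is amenable. This was known for hyperlinear groups. More generally, for non-amenable $G$ there is no unital embedding of $\Cr(G)$ into a tracial $\Cs$-algebra with the local lifting property. When $G$ is countable and has a non-amenable exact subgroup, we prove that $\Ext(\Cr(G))$ is not a group. This extends the theorem of Haagerup and Thorbj\o rnsen on free groups.
\end{abstract}

\maketitle

\section{Introduction}

A unital $\Cs$-algebra $A$ has the {\it local lifting property} (LLP) if every unital completely positive (ucp) map from $A$ to a quotient $\Cs$-algebra has a ucp lift on each finite dimensional operator subsystem. Kirchberg introduced this property in \cite{Kir93} and showed that it holds exactly when $A\odot B(\ell^2)$ has only one $\Cs$-norm. For separable $A$ it implies that the Brown--Douglas--Fillmore semigroup $\Ext(A)$ is a group. Nuclear $\Cs$-algebras have the LLP, as do the full $\Cs$-algebras of free groups.

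For full group $\Cs$-algebras there is now a long list of examples and non-examples (see \cite{FFW}, \cite{Ioa}, \cite{Roy}). For reduced group $\Cs$-algebras one expects a simple answer. Lance showed in \cite{Lan} that nuclearity of $\Cr(G)$, and even the weak expectation property (WEP), forces $G$ to be amenable. Does the LLP do the same?

The standard argument, which goes back to \cite{Kir93}, needs $G$ to be hyperlinear. One lifts an embedding of $\Cr(G)$ into a tracial ultraproduct of matrix algebras and concludes that the canonical trace is amenable (see \cite[Chapter 6]{BO}, and \cite{PRS} for recent obstructions of a related kind). As the LLP passes to the reduced $\Cs$-algebras of subgroups, this covers every group with a non-amenable hyperlinear subgroup. A positive solution of Connes' Embedding Problem would have covered the remaining groups, but the solution turned out to be negative \cite{MIP}. To our knowledge the question has remained open, and we settle it here.

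\begin{theorem*}
For a discrete group $G$ the following are equivalent:
\begin{enumerate}
\item $G$ is amenable;
\item $\Cr(G)$ has the LLP;
\item $\Cr(G)$ embeds unitally into a $\Cs$-algebra that has the LLP and a tracial state.
\end{enumerate}
\end{theorem*}

\noindent Neither hyperlinearity nor exactness is assumed. The proof applies equally to twisted group $\Cs$-algebras, and it has consequences for induced representations and crossed products.

Showing that $\Ext(A)$ is not a group is harder. The first example is due to Anderson \cite{And}, and the case of $\Cr(\F_2)$ waited for the random matrix theorem of Haagerup and Thorbj\o rnsen \cite{HT}. Their conclusion extends to each countable non-amenable group for which $\Cr(G)$ is MF, that is, embeds into some $\prod\M_{d_N}/\bigoplus\M_{d_N}$. This class has grown considerably (see \cite{GKMP} and its references), but membership is difficult to verify. Our second theorem requires no finite dimensional approximation of $G$.

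\begin{theorem*}
If a countable group $G$ has a non-amenable exact subgroup, then $\Ext(\Cr(G))$ is not a group.
\end{theorem*}

\begin{corollary*}
For a countable exact group $G$, the semigroup $\Ext(\Cr(G))$ is a group if and only if $G$ is amenable. It is not a group for any countable group containing $\F_2$.
\end{corollary*}

\noindent This includes $\mathrm{SL}_n(\mathbb Z)$ for $n\ge 3$ and all non-elementary hyperbolic groups. We do not know whether exactness can be removed here (Question \ref{question}).

Our argument has some resemblance to the method that Courtney and Shulman used in \cite{CS} to prove residual finite dimensionality for free products amalgamated over a central subalgebra. Given a representation and a vector that witnesses a norm, they replace the representation of each free factor by an absorbing one of the desired kind. They then correct it by a finite dimensional unitary, so that the vector still witnesses the norm. The corrections commute with the amalgam, and so the factors fit together again.

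We work with $A\otimes_{\max}\Cs(\F_n)$, which is the free product of $n$ copies of $A\otimes C(\mathbb T)$ amalgamated over $A$. Although the amalgam is not central, our corrections commute with it because they act on a separate tensor factor. For well chosen corrections, the part of the new representation that witnesses the norm extends to the free group factor $L(\F_n)$. We can then use the hyperlinearity of $\F_n$ in place of that of $G$. For the second theorem we make finite dimensional corrections on all the trees of a random forest at once.

Several ingredients are borrowed. Finite rank deformations of the regular representation are due to Pytlik and Szwarc \cite{PS}, and we use the versions of Bo\.zejko \cite{Boz} and Valette \cite{Val}. Burger, Ozawa and Thom \cite{BOT} induced them to groups containing $\F_2$, and Epstein and Monod \cite{EM} used random forests as substitutes for free subgroups. The splitting in Lemma \ref{split} comes from the theory of Littlewood functions (see \cite{Pis95}). To the best of our recollection, it is combined with random rank one matrices in a similar way in the solution of Dixmier's problem \cite{OAI}, and we claim no novelty for that device. Lemmas \ref{homotopy} and \ref{models} adapt arguments of Voiculescu \cite{Voi} and of Kerr and Nowak \cite{KN}.

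\section{Proofs}

We write $\lambda$ for left regular representations and $\tr$ for normalized traces. The first theorem uses two results of Kirchberg (\cite{Kir93}, see also \cite{Oza}).
\begin{enumerate}
\item[(K1)] If $A$ has the LLP and $W$ has the WEP, then $W\otimes_{\max}A=W\otimes_{\min}A$.
\item[(K2)] The von Neumann algebra of a countable residually finite group, in particular $L(\F_n)$, is a quotient of a $\Cs$-algebra with the WEP.
\end{enumerate}

\begin{definition}
Let $\Gamma$ be a group of unitaries in a unital $\Cs$-algebra. A {\it block system} for $\Gamma$ is a faithful unital representation of the $\Cs$-subalgebra generated by $\Gamma$ on a Hilbert space $H=\bigoplus_{x\in X}H_x$, where the summands are non-zero and are permuted by $\Gamma$. The formula $uH_x=H_{ux}$ then defines an action of $\Gamma$ on $X$.
\end{definition}

\begin{example}[Reduced group $\Cs$-algebras]\label{exgroup}
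Let $\gamma$ be a $\mathbb T$-valued $2$-cocycle on $G$. The unitary scalar multiples of the canonical generators of $\Cr(G,\gamma)$ form a group with block system $\ell^2(G)=\bigoplus_g\C\delta_g$. It acts on $X=G$ by left translations.
\end{example}

\begin{example}[Induced representations]\label{exind}
If $\pi$ is induced from a unitary representation of a subgroup $\Lambda\le G$, then $\pi(G)$ has a block system indexed by $G/\Lambda$.
\end{example}

We need three lemmas. The first is well known.

\begin{lemma}\label{split}
Let $u_1,\dots,u_n$ be permutations of a set $X$ whose sum has norm at most $r$ as an operator on $\ell^2(X)$. Then there is a partition $\{1,\dots,n\}\times X=E_1\sqcup E_2$ such that, for every $x\in X$,
$$|\{i:(i,x)\in E_1\}|\le r\quad\text{and}\quad|\{i:(i,u_i^{-1}x)\in E_2\}|\le r.$$
\end{lemma}

\begin{proof}
View $(i,x)$ as an edge from $x$ in a left copy of $X$ to $u_ix$ in a right copy. We must assign each edge to one of its endpoints so that no vertex receives more than $r$ edges. By compactness it is enough to do this for finite sets of edges. If such a set has left endpoints $P$ and right endpoints $Q$, its size is at most
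$$\Big\langle\sum_iu_i1_P,1_Q\Big\rangle\le r\sqrt{|P||Q|}\le \frac r2(|P|+|Q|).$$
So one of these endpoints has degree at most $r$. Assign its edges to it, delete them, and use induction.
\end{proof}

Put $L=\{\pm1,\dots,\pm n\}$. Let $s_1,\dots,s_n$ be the free generators of $\F_n$, and set $s_{-i}=s_i^{-1}$.

\begin{lemma}\label{vectors}
Fix $0<\theta<1$, and put $r=2n^\theta$ and $k=\lceil n^{(1+\theta)/2}\rceil$. For all large $n$ there are unit vectors $v_a\in\mathbb R^k$, $a\in L$, such that
\begin{enumerate}
\item[(i)] $|\langle v_a,v_b\rangle|^2\le 1/(2r)$ for $a\ne b$;
\item[(ii)] $\|\sum_{a\in I}v_av_a^*\|\le64$ for all $I\subseteq L$ with $|I|\le r$;
\item[(iii)] $\|\sum_{a\in L}v_av_a^*\|\le128\,n/k$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume $r\le k\le n$. Choose all coordinates independently and uniformly from $\{\pm k^{-1/2}\}$. By Hoeffding's inequality, (i) fails with probability at most $8n^2e^{-k/(4r)}$.

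Let $V_I$ be the matrix with columns $v_a$, $a\in I$. For fixed real unit vectors $x,y$, the same inequality gives $\mathbb P(|\langle V_Iy,x\rangle|>t)\le2e^{-kt^2/2}$. The unit sphere of $\mathbb R^m$ has a $\frac14$-net with at most $9^m$ points, and $\|V_I\|$ is at most twice the maximum of $|\langle V_Iy,x\rangle|$ over two such nets. Hence
$$\mathbb P(\|V_I\|>2t)\le2\cdot9^{k+|I|}e^{-kt^2/2}.$$
Taking $t=4$, we see that (ii) fails with probability at most $2(2n+1)^re^{-3k}$. Taking $t=4\sqrt{2n/k}$, we see that (iii) fails with probability at most $2e^{-7n}$. All three bounds tend to $0$.
\end{proof}

The next lemma supplies the finite dimensional corrections. It is a special case of a theorem of Bo\.zejko, with an explicit model.

\begin{lemma}[Bo\.zejko \cite{Boz}]\label{correct}
Given unit vectors $v_a\in\C^k$, $a\in L$, put $T_a=v_av_{-a}^*$. There is a unitary representation $\omega$ of $\F_n$ on $\ell^2(\F_n)\otimes\C^k$ such that
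$$\langle\omega(w)(\delta_e\otimes y),\delta_e\otimes y'\rangle=\langle T_{a_1}\cdots T_{a_l}y,y'\rangle$$
for all reduced words $w=s_{a_1}\cdots s_{a_l}$ and all $y,y'\in\C^k$.
\end{lemma}

\begin{proof}
Let $R_a$ exchange the orthogonal unit vectors $\delta_e\otimes v_{-a}$ and $\delta_{s_{-a}}\otimes v_a$ and fix their orthogonal complement. Put $\omega(s_a)=(\lambda(s_a)\otimes1)R_a$. Since $\lambda(s_a)\otimes1$ conjugates $R_a$ to $R_{-a}$, we have $\omega(s_{-a})=\omega(s_a)^{-1}$. So $\omega$ is a representation, and
$$\omega(s_a)(\delta_e\otimes y)=\delta_e\otimes T_ay+\delta_{s_a}\otimes(y-v_{-a}v_{-a}^*y).$$
If $b\neq-a$, a vector supported on reduced words beginning with $s_b$ is fixed by $R_a$. Its image under $\omega(s_a)$ is therefore supported on words beginning with $s_a$. By induction on $l$, the vector $\omega(w)(\delta_e\otimes y)-\delta_e\otimes T_{a_1}\cdots T_{a_l}y$ is supported on words beginning with $s_{a_1}$.
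\end{proof}

\begin{theorem}\label{main}
Let $A$ be a unital $\Cs$-algebra with the LLP, and let $\Gamma$ be a group of unitaries in $A$ with a block system $H=\bigoplus_{x\in X}H_x$. Suppose that $A$ has a state $\varphi$ which is invariant under conjugation by $\Gamma$. Then $\ell^\infty(X)$ has a $\Gamma$-invariant mean.
\end{theorem}

\begin{proof}
Suppose there is no such mean. Then the permutation representation $\kappa$ of $\Gamma$ on $\ell^2(X)$ has no almost invariant vectors. So there are a finite symmetric set $S\subseteq\Gamma$ containing $1$ and a number $0<\theta<1$ with $\|\sum_{u\in S}\kappa(u)\|\le|S|^\theta$. For large $m$, let $n=|S|^m$ and list the products of $m$ elements of $S$, with repetitions, as $u_1,\dots,u_n$. Put $u_{-i}=u_i^*$, and let $w\mapsto u_w$ be the homomorphism $\F_n\to\Gamma$ sending $s_i$ to $u_i$. Take $r$, $k$, $v_a$ from Lemma \ref{vectors} and $T_a$, $\omega$ from Lemma \ref{correct}. By construction,
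\begin{equation}\label{gap}
\Big\|\sum_{a\in L}\kappa(u_a)\Big\|=2\Big\|\sum_{i=1}^n\kappa(u_i)\Big\|\le r.
\end{equation}

We first claim that, for arbitrary contractions $b_1,\dots,b_n$ on a Hilbert space $H'$,
\begin{equation}\label{upper}
\Big\|\sum_{i=1}^nT_i\otimes b_i\otimes u_i\Big\|_{\min}\le200\sqrt{n/k}.
\end{equation}
This norm can be computed on $\C^k\otimes H'\otimes H$. Let $\eta,\zeta$ be unit vectors there, with components $\eta_x,\zeta_x\in\C^k\otimes H'\otimes H_x$, and set
$$\alpha(i,x)=\|(v_{-i}^*\otimes1)\eta_x\|,\qquad\beta(i,x)=\|(v_i^*\otimes1)\zeta_{u_ix}\|.$$
Then
$$\Big|\Big\langle\sum_i(T_i\otimes b_i\otimes u_i)\eta,\zeta\Big\rangle\Big|\le\sum_{i,x}\alpha(i,x)\beta(i,x).$$
By (iii), both $\sum\alpha^2$ and $\sum\beta^2$ are at most $128n/k$. For the partition of Lemma \ref{split}, (ii) gives $\sum_{E_1}\alpha^2\le64$ and $\sum_{E_2}\beta^2\le64$. The Cauchy--Schwarz inequality, applied on $E_1$ and $E_2$ separately, yields $\sum\alpha\beta\le16\sqrt{128n/k}$. This proves (\ref{upper}).

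Next we construct a representation of $L(\F_n)\otimes_{\max}A$. Let $(\pi,H_\varphi,\xi)$ be the GNS triple of $\varphi$. By invariance of $\varphi$, the formula $\rho(u)\pi(z)\xi=\pi(zu^*)\xi$, $z\in A$, defines a unitary representation $\rho$ of $\Gamma$ commuting with $\pi(A)$. On $H_\varphi\otimes\ell^2(\F_n)\otimes\C^k$ put
$$\sigma(w)=\rho(u_w)\otimes\omega(w),\qquad\xi_y=\xi\otimes\delta_e\otimes y\quad(y\in\C^k).$$
The representation $\sigma$ commutes with $\pi(A)\otimes1$.

The unitaries $u_a\otimes\bar u_a$ permute the subspaces $H_x\otimes\bar H$ of $H\otimes\bar H$. Replacing a vector by the family of norms of its components, we deduce from (\ref{gap}) that $\|\sum_au_a\otimes\bar u_a\|_{\min}\le r$. Therefore
$$\sum_{|w|=l}|\varphi(u_w)|^2\le(\varphi\otimes\bar\varphi)\Big(\Big(\sum_{a\in L}u_a\otimes\bar u_a\Big)^l\Big)\le r^l.$$
For a reduced word $s_{a_1}\cdots s_{a_l}$, (i) gives
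$$\|T_{a_1}\cdots T_{a_l}\|^2=\prod_{j<l}|\langle v_{a_{j+1}},v_{-a_j}\rangle|^2\le(2r)^{1-l}.$$
So for every unit vector $y$,
$$\sum_{w\in\F_n}|\langle\sigma(w)\xi_y,\xi_y\rangle|^2\le1+\sum_{l\ge1}r^l(2r)^{1-l}<\infty.$$
By Godement's theorem \cite[13.8.6]{Dix}, a square summable positive definite function is the coefficient of a vector in the regular representation. Hence the cyclic subrepresentation of $\sigma$ generated by $\xi_y$ is contained in $\lambda$.

Let $q\in\Cs(\F_n)^{**}$ be the central support of $\lambda$, so that $q\Cs(\F_n)^{**}\cong L(\F_n)$, and let $H_0$ be the range of $\sigma(q)$. We have just shown that $H_0$ contains every $\xi_y$. It is invariant under $\pi(A)\otimes1$, because $\sigma(q)\in\sigma(\F_n)''$. Thus $\sigma$ and $\pi\otimes1$ define a representation of $L(\F_n)\otimes_{\max}A$ on $H_0$.

By (K2), $L(\F_n)$ is a quotient of an algebra $W$ with the WEP. Lift each $\lambda(s_i)$ to a contraction $b_i\in W$. By (K1), our representation gives a representation $\Pi$ of $W\otimes_{\min}A$. Since $\pi(u_i)\rho(u_i)\xi=\xi$,
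$$\langle\Pi(b_i\otimes u_i)\xi_y,\xi_{y'}\rangle=\langle T_iy,y'\rangle.$$
Let $e_1,\dots,e_k$ be the standard basis of $\C^k$, and consider the unit vector $\Xi=k^{-1/2}\sum_je_j\otimes\xi_{e_j}$ in $\C^k\otimes H_0$. Each $T_i$ is real and has Hilbert--Schmidt norm $1$, so
$$\Big\langle\sum_{i=1}^n\big(T_i\otimes\Pi(b_i\otimes u_i)\big)\Xi,\Xi\Big\rangle=\frac1k\sum_{i,j,j'}\langle T_ie_j,e_{j'}\rangle^2=\frac nk.$$
With (\ref{upper}) this gives $n/k\le200\sqrt{n/k}$. But $n/k\to\infty$ as $m\to\infty$, a contradiction.
\end{proof}

\begin{remark}
The state $\varphi$ cannot be omitted, since $\Cr(\F_2)$ is a unital subalgebra of the nuclear algebra $C(\partial\F_2)\rtimes_r\F_2$.
\end{remark}

The first theorem of the introduction is the case $\gamma=1$ of the following.

\begin{corollary}\label{groups}
Let $\gamma$ be a $\mathbb T$-valued $2$-cocycle on a discrete group $G$. Then $G$ is amenable if and only if $\Cr(G,\gamma)$ has the LLP, if and only if $\Cr(G,\gamma)$ embeds unitally into a $\Cs$-algebra with the LLP and a tracial state.
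\end{corollary}

\begin{proof}
If $G$ is amenable, then $\Cr(G,\gamma)$ is nuclear and so has the LLP. The second condition implies the third because $\Cr(G,\gamma)$ has a tracial state. The third implies the first by Theorem \ref{main} and Example \ref{exgroup}.
\end{proof}

\begin{corollary}
Let $\pi$ be induced from a representation of $\Lambda\le G$. If the $\Cs$-algebra generated by $\pi(G)$ has the LLP and a tracial state, then $\Lambda$ is co-amenable in $G$.
\end{corollary}

\begin{proof}
Apply Theorem \ref{main} to Example \ref{exind}.
\end{proof}

\begin{corollary}
If a non-amenable group $G$ acts on a unital $\Cs$-algebra $B$ and fixes a state, then $B\rtimes_rG$ fails the LLP.
\end{corollary}

\begin{proof}
Compose the state with the conditional expectation onto $B$, and apply Theorem \ref{main} to the canonical unitaries.
\end{proof}

We turn to extensions. For a separable unital $A$, an element of $\Ext(A)$ is represented by a unital embedding of $A$ into the Calkin algebra. It is invertible exactly when this embedding has a ucp lift \cite{Arv}. We therefore need a non-liftable map that is also multiplicative. We will obtain it from a norm continuous path of representations, with the help of three more lemmas.

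Let $\mathcal T$ be a tree with root $o$, and let $0\le t<1$. Define vectors in $\ell^2(\mathcal T)$ by
$$\xi^o_t(o)=\delta_o,\qquad\xi^o_t(x)=t\,\xi^o_t(x^-)+\sqrt{1-t^2}\,\delta_x,$$
where $x^-$ is the neighbor of $x\neq o$ in the direction of $o$. These vectors span a dense subspace, and induction gives $\langle\xi_t^o(x),\xi_t^o(y)\rangle=t^{d(x,y)}$. So for two roots $o,o'$ there is a unique unitary $U_t(o',o)$ sending each $\xi^o_t(x)$ to $\xi_t^{o'}(x)$. Note that $U_0(o',o)=1$.

\begin{lemma}[Pytlik--Szwarc \cite{PS}, Valette \cite{Val}]\label{trees}
The unitary $U_t(o',o)$ fixes $\delta_x$ for every $x$ outside the geodesic $[o,o']$. On $[0,\frac9{10}]$ the map $t\mapsto U_t(o',o)$ is Lipschitz in norm, with a constant independent of $\mathcal T$, $o$ and $o'$.
\end{lemma}

\begin{proof}
Outside the geodesic, $x^-$ is the same for both roots, which gives the first claim. Write the geodesic as $o=x_0,\dots,x_l=o'$. The recursion gives $U_t(o',o)\delta_{x_0}=\xi_t^{o'}(x_0)$ and
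$$U_t(o',o)\delta_{x_j}=\sqrt{1-t^2}\,\xi_t^{o'}(x_j)-t\delta_{x_{j-1}}\qquad(j\ge1).$$
So the $(i,j)$ entry is $0$ for $i<j-1$ and $-t$ for $i=j-1$. For $i\ge j$ it is $(1-t^2)^{\epsilon/2}t^{i-j}$ with $\epsilon\in\{0,1,2\}$. The derivatives of the entries are bounded by a constant multiple of $(1+|i-j|)(9/10)^{|i-j|}$, and the Schur test finishes the proof.
\end{proof}

\begin{lemma}[cf.\ Voiculescu \cite{Voi}]\label{homotopy}
Let $A$ be separable and unital, let $J$ be an ideal in a unital $\Cs$-algebra $D$, and let $P\in J$. Let $\rho_t:A\to D$, $0\le t\le t_0$, be a point-norm continuous path of unital $*$-homomorphisms. Then there are ucp maps $\psi_k:A\to D$ such that, for all $a,b\in A$,
$$\psi_k(a)-\rho_0(a)\in J,\quad\|\psi_k(ab)-\psi_k(a)\psi_k(b)\|\to0,\quad\|(\psi_k(a)-\rho_{t_0}(a))P\|\to0.$$
\end{lemma}

\begin{proof}
Rescale so that $t_0=1$. Let $(e_\alpha)$ be an approximate unit of $J$ that is quasicentral in $D$ \cite{Arv}. For $0\le j\le m$ put $f_j(t)=\max(0,1-|mt-j|)^{1/2}$, so that $\sum_jf_j^2=1$ on $[0,1]$. Define ucp maps
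$$\psi_{m,\alpha}(a)=\sum_{j=0}^mf_j(e_\alpha)\rho_{j/m}(a)f_j(e_\alpha).$$
They agree with $\rho_0$ modulo $J$. Since $f_j(e_\alpha)x\to f_j(1)x$ for $x\in J$, we also have $\psi_{m,\alpha}(a)P\to\rho_1(a)P$ for each fixed $m$.

In the algebra of bounded nets in $D$ modulo null nets, $(e_\alpha)$ commutes with $D$ and so defines a $*$-homomorphism on $C([0,1],D)$. The class of $(\psi_{m,\alpha}(a))_\alpha$ is the image of the function $t\mapsto\sum_jf_j(t)^2\rho_{j/m}(a)$. As $m\to\infty$, these functions converge uniformly to $t\mapsto\rho_t(a)$. Hence
$$\lim_m\limsup_\alpha\|\psi_{m,\alpha}(ab)-\psi_{m,\alpha}(a)\psi_{m,\alpha}(b)\|=0.$$
Separability of $A$ lets us select the required sequence.
\end{proof}

Write $\mathcal Q$ for an algebra of the form $\prod_N\M_{d_N}/\bigoplus_N\M_{d_N}$. If $x_1,\dots,x_m$ lie in an exact $\Cs$-algebra and $(b_j^{(N)})_N$ represents $b_j\in\mathcal Q$, the definition of exactness gives
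\begin{equation}\label{exact}
\limsup_N\Big\|\sum_jx_j\otimes b_j^{(N)}\Big\|=\Big\|\sum_jx_j\otimes b_j\Big\|_{\min}.
\end{equation}

\begin{lemma}[cf.\ Kerr--Nowak \cite{KN}]\label{models}
Let $\F_2$ act on a probability space $(Y,\mu)$, preserving $\mu$. Let $C\subseteq L^\infty(Y)$ be an invariant unital $\Cs$-subalgebra generated by countably many projections. Then there is a unital $*$-homomorphism $\iota:C\rtimes_r\F_2\to\mathcal Q$ such that $\tr(f^{(N)})\to\int f\,d\mu$ whenever $f\in C$ and $(f^{(N)})$ represents $\iota(f)$.
\end{lemma}

\begin{proof}
Exhaust a countable invariant Boolean algebra generating $C$ by increasing finite partitions $\mathcal P_N$. Let $\mathcal P'_N=\mathcal P_N\vee s_1^{-1}\mathcal P_N\vee s_2^{-1}\mathcal P_N$, discarding null sets. The weights $m_q=\mu(q)$, $q\in\mathcal P_N'$, solve the rational linear system
$$\sum_{q\subseteq p}m_q=\sum_{q\subseteq s_i^{-1}p}m_q\qquad(p\in\mathcal P_N,\ i=1,2).$$
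So it has a solution in positive integers whose normalization is within $1/N$ of $(\mu(q))_q$ in $\ell^1$-norm. Represent the span of $\mathcal P'_N$ unitally on a finite dimensional space by $\pi_N$, with $\pi_N(1_q)$ of rank $m_q$. Choose unitaries $V_{i,N}$ conjugating $\pi_N(1_{s_i^{-1}p})$ to $\pi_N(1_p)$ for all $p\in\mathcal P_N$.

These data give a covariant representation $(\pi,V)$ in an algebra $\mathcal Q$. By Fell absorption, $(\pi\otimes1,V\otimes\lambda)$ defines a $*$-homomorphism $C\rtimes_r\F_2\to\mathcal Q\otimes_{\min}\Cr(\F_2)$. Now evaluate a $*$-polynomial in the generators at $\pi_N(1_p)\otimes1$ and $V_{i,N}\otimes\lambda(s_i)$. Since $\Cr(\F_2)$ is exact, (\ref{exact}) shows that the upper limit of the resulting norms is at most the norm of the polynomial in $C\rtimes_r\F_2$.

By \cite{HT}, $\Cr(\F_2)$ embeds unitally into an algebra $\mathcal Q$, and this embedding is completely isometric. For each $N$ we may therefore replace $\lambda(s_1),\lambda(s_2)$ by unitary matrices, changing the norms of the first $N$ polynomials with coefficients in $\mathbb Q(i)$ by at most $1/N$. The resulting matrices define $\iota$, and the traces of the $\pi_N(1_p)$ are unchanged.
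\end{proof}

From now on $G$ is countable, $A=\Cr(G)\subseteq B(\ell^2(G))$, $\K$ is the algebra of compact operators on $\ell^2(G)$, and $p_e\in\K$ is the projection onto $\C\delta_e$.

\begin{proposition}\label{perturb}
Let $\Lambda\le G$ be non-amenable. There is a probability measure preserving action of $\F_2$ on a space $(Y,\mu)$ with the following property. Writing $B=L^\infty(Y)\rtimes_r\F_2$, one can find a measurable set $Z\subseteq Y$, a map $\Phi:A\to B$, a finitely supported family $(b_h)_{h\in\Lambda}$ in $B$, and ucp maps $\psi_k:A\to A\otimes1+\K\otimes B$ such that
\begin{enumerate}
\item[(a)] $\psi_k(a)-a\otimes1\in\K\otimes B$ and $\|\psi_k(aa')-\psi_k(a)\psi_k(a')\|\to0$ for $a,a'\in A$;
\item[(b)] $P\psi_k(a)P\to p_e\otimes\Phi(a)$ in norm for $a\in A$, where $P=p_e\otimes1_Z$;
\item[(c)] $\|\sum_h\lambda(h)\otimes b_h\|_{\min}\le2\sqrt3$;
\item[(d)] $f=\sum_hb_h^*\Phi(\lambda(h))$ lies in $L^\infty(Y)$, and $\int f\,d\mu>2\sqrt3$.
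\end{enumerate}
\end{proposition}

\begin{proof}
By the theorem of Gaboriau and Lyons \cite{GL}, $\F_2$ has an essentially free measure preserving action on $[0,1]^\Lambda$ whose orbits lie in those of the Bernoulli shift. Pull its $\Lambda$-valued cocycle back along the restriction map from $Y=[0,1]^G$. After discarding a null set, we obtain free measure preserving actions of $G$ and $\F_2$ on $Y$ related by
$$w\cdot z=c(w,z)z,\qquad c(w,z)\in\Lambda.$$
Represent $B$ faithfully on the direct integral of the spaces $\ell^2(\F_2\cdot z)$. Functions act by multiplication, and the canonical unitaries act by $\theta_w\delta_{z'}=\delta_{w\cdot z'}$. The operators below are measurable fields on the spaces $\ell^2(G)\otimes\ell^2(O)=\ell^2(G\times O)$, where $O$ is an $\F_2$-orbit.

The formulas
$$h(g,z)=(hg,z),\qquad w\cdot(g,z)=(g\,c(w,z)^{-1},w\cdot z)$$
define commuting free actions of $G$ and $\F_2$ on $G\times Y$. Each $\F_2$-orbit $\mathcal T$ in $G\times Y$ is a $4$-regular tree on which the first coordinate is injective. Enumerate $G$ starting with $e$, and let the root $o(\mathcal T)$ be the vertex whose first coordinate occurs earliest. For $x\in\mathcal T$ write $\xi_t(x)=\xi_t^{o(\mathcal T)}(x)$.

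The group $G$ permutes these trees by isomorphisms. So for $0\le t\le t_0=9/10$, the formula
$$\rho_t(h)\xi_t(x)=\xi_t(hx)$$
defines a unitary representation of $G$ on each $\ell^2(G\times O)$. A tree in $G\times O$ contains exactly one point with a given second coordinate. Hence $G$ permutes the summands $\ell^2(\mathcal T)$ freely, and $\rho_t$ is a multiple of the regular representation. In particular it extends to $A$. Moreover,
$$\rho_t(h)=\Big(\bigoplus_{\mathcal T}U_t\big(o(\mathcal T),h\,o(h^{-1}\mathcal T)\big)\Big)(\lambda(h)\otimes1).$$
By Lemma \ref{trees}, the path $\rho_t$ is point-norm continuous on $A$, and $\rho_0(a)=a\otimes1$.

Let $D_0$ be the $\Cs$-algebra generated by all the $\rho_t(A)$, and put
$$J=\{x\in\K\otimes B:\ dxd'\in\K\otimes B\text{ for all }d,d'\in D_0\}.$$
Then $J$ is an ideal in the $\Cs$-algebra $D=D_0+J$. We now choose $Z$ so that $P\in J$.

Consider a product $d=\rho_{t_1}(h_1)\cdots\rho_{t_l}(h_l)$. By Lemma \ref{trees}, $d\delta_{(e,z)}$ is supported on points $(g,w\cdot z)$ with $(g,w)$ in a finite set $E(h_1,\dots,h_l;z)$. This set depends measurably on $z$ and does not depend on $t_1,\dots,t_l$. There are only countably many tuples $(h_1,\dots,h_l)$. So there is a set $Z$ with $\mu(Z)>0.99$ on which each function $z\mapsto E(h_1,\dots,h_l;z)$ takes finitely many values. We require the same of $c(s,\cdot)$ for $s\in S=\{s_1^{\pm1},s_2^{\pm1}\}$.

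Then $dP$ is a finite sum of terms $\delta_g\delta_e^*\otimes\theta_wf_{g,w}$ with $f_{g,w}\in L^\infty(Y)$. Thus $D_0P\subseteq\K\otimes B$, and $P\in J$ because $dPd'=(dP)(d'^*P)^*$. Define $\Phi$ by $P\rho_{t_0}(a)P=p_e\otimes\Phi(a)$. Lemma \ref{homotopy} now gives (a) and (b).

Put
$$b_h=\sum_{s\in S}1_Z\,\theta_s\,1_{\{z\in Z:\ c(s,z)=h\}}.$$
Only finitely many $b_h$ are non-zero. The operator $\sum_h\lambda(h)\otimes b_h$ is a compression of the adjacency operator of the free action $(g,z)\mapsto(c(w,z)g,w\cdot z)$ of $\F_2$. The adjacency operator of a $4$-regular tree has norm $2\sqrt3$, which proves (c).

Finally, each point $(e,z)$ is a root, so $\delta_{(e,z)}=\xi_{t_0}((e,z))$. It follows that $\Phi(\lambda(h))\delta_z=t_0^{|w|}\delta_{hz}$ if $z,hz\in Z$ and $hz=w\cdot z$, and that $\Phi(\lambda(h))\delta_z=0$ otherwise. Similarly, $b_h\delta_z=\delta_{hz}$ if $z,hz\in Z$ and $hz\in S\cdot z$, and $b_h\delta_z=0$ otherwise. Therefore
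$$f=t_0\sum_{s\in S}1_{Z\cap s^{-1}\cdot Z},\qquad\int f\,d\mu\ge4\cdot0.9\cdot0.98>3.5>2\sqrt3.\qedhere$$
\end{proof}

\begin{theorem}\label{ext}
If a countable group $G$ has a non-amenable exact subgroup $\Lambda$, then $\Ext(\Cr(G))$ is not a group.
\end{theorem}

\begin{proof}
Take the data of Proposition \ref{perturb}. By separability there is an algebra $C$ as in Lemma \ref{models}, containing $1_Z$ and $f$, such that $B_0=C\rtimes_r\F_2$ contains $\Phi(A)$ and the $b_h$, and every $\psi_k$ takes values in $E=A\otimes1+\K\otimes B_0$. Let $\iota$ be given by that lemma. For $b\in B_0$, fix a sequence $(b^{(N)})$ representing $\iota(b)$ with $\|b^{(N)}\|\le\|b\|$.

Put $H_N=\ell^2(G)\otimes\C^{d_N}$. Since $G$ is infinite, $A\cap\K=0$, so the sum defining $E$ is direct. The assignments
$$a\otimes1\mapsto(a\otimes1)_N,\qquad x\otimes b\mapsto(x\otimes b^{(N)})_N\qquad(a\in A,\ x\in\K,\ b\in B_0)$$
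thus define a $*$-homomorphism $\tilde\iota:E\to\prod B(H_N)/\bigoplus B(H_N)$. By (a), we can represent $\tilde\iota(\psi_k(\lambda(h)))$ by a sequence $(y_{k,N}(h))_N$ of compact perturbations of $\lambda(h)\otimes1$. Take $y_{k,N}(e)=1$, and extend $y_{k,N}$ linearly to $\C G$.

Choose $N_1<N_2<\cdots$ so that $y_k=y_{k,N_k}$ and $P_k=p_e\otimes1_Z^{(N_k)}$ satisfy
\begin{gather}
\|y_k(gh)-y_k(g)y_k(h)\|\to0,\qquad\|y_k(h^{-1})-y_k(h)^*\|\to0,\label{mult}\\
\limsup_k\|y_k(a)\|\le\|\lambda(a)\|,\label{bound}\\
\|P_ky_k(h)P_k-p_e\otimes\Phi(\lambda(h))^{(N_k)}\|\to0\label{corner}
\end{gather}
for all $g,h\in G$ and all $a\in\C G$ with coefficients in $\mathbb Q(i)$. This is possible because there are countably many conditions, and by (a) and (b) each holds when we let first $N\to\infty$ and then $k\to\infty$.

Let $y=\bigoplus_ky_k$. The operators in (\ref{mult}) are compact, so $y$ is a unital $*$-homomorphism modulo the compacts. Each $y_k(a)$ has essential norm $\|\lambda(a)\|$, so by (\ref{bound}) the same is true of $y(a)$. Hence $y$ induces a unital embedding of $A$ into the Calkin algebra of $\bigoplus_kH_{N_k}$.

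Suppose this embedding has a ucp lift. Compress the lift to the $k$th summand, and multiply on both sides by $P_k$. Taking the $1_Z^{(N)}$ self-adjoint, we obtain completely contractive maps $\phi_k:A\to\M_{d_{N_k}}$. The lift differs from $y$ by compact operators, so (\ref{corner}) gives
$$\|\phi_k(\lambda(h))-\Phi(\lambda(h))^{(N_k)}\|\to0\qquad(h\in G).$$
For matrices one has $|\sum_h\tr(z_h^*x_h)|\le\|\sum_hx_h\otimes\bar z_h\|$. As $\lambda$ is equivalent to its conjugate, we get
\begin{align*}
\int f\,d\mu&=\lim_k\sum_h\tr\big((b_h^{(N_k)})^*\phi_k(\lambda(h))\big)\\
&\le\limsup_k\Big\|\sum_{h\in\Lambda}\lambda(h)\otimes b_h^{(N_k)}\Big\|\le2\sqrt3.
\end{align*}
The last step uses (\ref{exact}) for the exact algebra $\Cr(\Lambda)$, followed by (c). This contradicts (d), so the extension is not invertible.
\end{proof}

\begin{corollary}
For a countable exact group $G$, $\Ext(\Cr(G))$ is a group if and only if $G$ is amenable. It is not a group for any countable group containing $\F_2$.
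\end{corollary}

\begin{proof}
For amenable $G$, the Choi--Effros lifting theorem \cite{CE} shows that every extension is invertible. For the other assertions, apply Theorem \ref{ext} with $\Lambda=G$ or $\Lambda=\F_2$.
\end{proof}

Corollary \ref{groups} holds for every group, while Theorem \ref{ext} says nothing about a non-amenable group whose exact subgroups are all amenable.

\begin{question}\label{question}
Is there a countable non-amenable group $G$ for which $\Ext(\Cr(G))$ is a group?
\end{question}

Exactness of $\Lambda$ is used only in the last inequality of the proof of Theorem \ref{ext}. In Theorem \ref{main} its role is played by (\ref{upper}), which holds for all contractions $b_i$. To use that estimate for extensions, one would like to deform the representation from Theorem \ref{main} to a spatial one, keeping the action of $\F_n$ fixed and moving the action of $\Cr(G)$ continuously in the point-norm topology. We have not found such a deformation.

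\end{document}
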